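\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,tikz-cd,titlesec}
\titleformat{\section}{\centering\normalfont\scshape}{\thesection.}{0.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{0.5em}{}[.]
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}\newcommand{\VV}{\mathbb V}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
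\newcommand{\cM}{\mathcal M}\newcommand{\cH}{\mathcal H}
\newcommand{\fp}{\mathfrak p}\newcommand{\fl}{\mathfrak l}\newcommand{\fP}{\mathfrak P}
\newcommand{\fm}{\mathfrak m}\newcommand{\fB}{\mathfrak B}
\newcommand{\bK}{\mathbf K}\newcommand{\bG}{\mathbf G}
\newcommand{\bmu}{\boldsymbol\mu}\newcommand{\brho}{\boldsymbol\rho}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\rec}{rec}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dv}{div}

\title{\large Algebraicity of rigid meromorphic cocycles on toric cycles\\ of Hilbert modular surfaces}
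\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a rational quadratic space of signature $(2,2)$ and non-square discriminant, split at an odd prime $p$. We prove that its $p$-adic Borcherds products take algebraic values on the toric cycles of totally real quartic fields unramified at $p$, as conjectured by Darmon, Gehrmann and Lipnowski. After raising to a power, the values lie in ring class fields, satisfy a reciprocity law and have an explicit factorization. We deduce that they generate all CM ring class fields of conductor prime to $p$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Singular moduli for totally real fields}
On a Hilbert modular surface, a suitably normalized Borcherds product of weight zero takes algebraic values at the points attached to a quartic CM field. Bruinier and Yang \cite{BY} found the factorization of their norms. For a totally real quartic field the point becomes a flat torus of dimension two, which has no algebraic structure.

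For closed geodesics on modular curves, Darmon and Vonk \cite{DV} proposed $p$-adic \emph{rigid meromorphic cocycles} as a substitute for modular functions. Darmon, Gehrmann and Lipnowski \cite{DGL} defined such cocycles for orthogonal groups of any signature and conjectured that their special values are algebraic. For definite forms in few variables this is a matter of complex multiplication. For indefinite quaternary forms of non-square discriminant, the evidence known to us is numerical \cite{DGL,GGM}.

Two results suggest an approach. Darmon, Pozzi and Vonk \cite{DPV} proved the algebraicity of values of the Dedekind--Rademacher cocycle, which has no zeros or poles, by deforming a Hilbert Eisenstein series of weight one and restricting it to the diagonal. The weight one form that belongs to a general toric cycle is identified in \cite{Br}.

\begin{thm*}[Branchereau]
The Kudla--Millson lift of a toric cycle, weighted by an odd character $\chi$, is the diagonal restriction of a Hilbert theta series $\theta_\chi$ of parallel weight one.
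\end{thm*}

In \cite[Remark 1.2]{Br} it is suggested that the underlying seesaw may bear on the conjecture of \cite{DGL}. We show that a first order deformation of this seesaw proves the algebraicity for Hilbert modular surfaces and their compact forms.

\subsection{Main result}
Let $(V,Q)$ be a rational quadratic space of signature $(2,2)$ whose discriminant is not a square. The group $G=\Spin_V$ is the norm one group of a totally indefinite quaternion algebra over a real quadratic field. Its symmetric space $X_\infty$ is a product of two upper half planes. Let $p$ be an odd prime at which $V$ is a sum of two hyperbolic planes. The $p$-adic symmetric space $X_p=\cH_p\times\cH_p$ is a product of two Drinfeld half planes, and is open in the quadric of isotropic lines. A positive vector $v$ cuts out a cycle $\Delta_{v,\infty}\subset X_\infty$ of codimension two and a divisor $\Delta_{v,p}\subset X_p$.

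Let $L_\circ$ be an even lattice, self-dual at $p$, and put $L=L_\circ[1/p]$. Let $\Gamma\subset\SO(L)$ be a congruence subgroup of trivial real spinor norm that acts trivially on $L^\#/L$. For $\beta\in L^\#/L$ and a positive $p$-integral rational number $m$, the Kudla--Millson divisor $\mathscr D_{m,\beta}$ is the class of the $2$-cocycle
\[
\sigma\longmapsto\sum_{v\in\beta,\ Q(v)=m}(\sigma\cap\Delta_{v,\infty})\,\Delta_{v,p}.
\]
Let $\cM^\times$ be the group of meromorphic functions on $X_p$ whose divisor is a locally finite combination of the $\Delta_{v,p}$. A rigid meromorphic cocycle is a class $J\in H^2(\Gamma,\cM^\times)$ with
\begin{equation}\label{div}
\dv J=\sum c(m,\beta)\,\mathscr D_{m,\beta}
\end{equation}
for a finite family of integers $c(m,\beta)$. For a series $g=\sum g(m,\beta)q^m\mathfrak e_\beta$ put $\langle c,g\rangle=\sum c(m,\beta)g(m,\beta)$. Let $M_2(\Gamma_0(p),\omega_L)$ be the space of holomorphic forms of weight two for the Weil representation $\omega_L$. We call $J$ a \emph{$p$-adic Borcherds product} if
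\begin{equation}\label{bor}
\langle c,g\rangle=0\qquad\text{for all } g\in M_2(\Gamma_0(p),\omega_L).
\end{equation}
This imposes finitely many linear conditions. By Gehrmann and Sprehe \cite{GS}, the obstructions to solving \eqref{div} lie in a finitely generated group. Hence the families $c$ of $p$-adic Borcherds products have finite corank among all families.

Let $E$ be a totally real quartic field with a quadratic subfield $F$, and write $z\mapsto\bar z$ for the involution of $E/F$. Suppose that $V=E$ with $Q(z)=\Tr_{F/\Q}(\alpha z\bar z)$ for some $\alpha\in F^\times$. The elements of relative norm one form a maximal torus $T\subset\SO_V$. An embedding $\iota\colon E\to\C_p$ determines an isotropic vector $\tilde x$ by $\langle z,\tilde x\rangle=\iota(z)$. If its line $x$ lies in $X_p$, it is called a \emph{big special point}. It lies on no $\Delta_{v,p}$, and its stabilizer in $\Gamma$ has a subgroup $U\simeq\Z^2$ of finite index. The value $J[x]\in\C_p^\times$ is obtained by evaluating $J|_U$ at $x$ and pairing with a generator of $H_2(U,\Z)$. Shrinking $U$ raises it to a power.

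Extend $\iota$ to $\Qb$. A ring class field of $E/F$ is a finite abelian extension of $E$ whose Artin map $\rec$ is trivial on $\A_F^\times$. We normalize $\rec$ to send uniformizers to arithmetic Frobenius elements.

\begin{thm}\label{main}
Let $J$ be a $p$-adic Borcherds product and $x$ a big special point such that $p$ is unramified in $E$. Then $J[x]$ is algebraic. More precisely, there are a ring class field $H$ of conductor prime to $p$ and an element $u\in H^\times\otimes\Q$ with the following properties.
\begin{enumerate}
\item We have $J[x]=\iota(u)$ in $\C_p^\times\otimes\Q$.
\item Let $z$ be a finite id\`ele of $E$, trivial at $p$, and put $t=z/\bar z$. Let $J_t$ be a rigid meromorphic cocycle for $t^{-1}L$ with the same coefficients $c$ as $J$. Then $J_t[x]=\iota(\rec(z)u)$, when both values are computed with the same $U$.
\item Let $\fp_1$ be the prime of $F$ induced by $\iota$. Suppose that a prime of $H$ above a prime $v\nmid p$ of $F$ divides $u$. Then there is a totally positive $\nu\in F$, whose trace is one of the $m$ occurring in \eqref{div}, such that $\nu/\alpha$ fails to be a local norm from $E$ exactly at $\fp_1$ and $v$. It lies in a fractional ideal depending only on $L$ and $\alpha$.
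\end{enumerate}
\end{thm}

The exponents in (3) are finite sums of products of local densities; see \eqref{bnu} and \eqref{divB}. There is no condition on the level, on the conductor of $x$ or on the class number. The field $E$ is either cyclic or not Galois over $\Q$.

The proof deforms $\theta_\chi$ in the seesaw
\[
\begin{tikzcd}
\SO_V(\Q)\arrow[dash,dr]&\SL_2(F)\\
T(\Q)\arrow[dash,u]\arrow[dash,ru]&\SL_2(\Q).\arrow[dash,u]
\end{tikzcd}
\]
In the derivative, the Fourier coefficients at $\nu=\alpha z\bar z$ add up to logarithms of special values. The coefficients at the indices in (3) are values of a Galois cocycle at Frobenius elements. Modularity of the diagonal restriction relates the two in the same way as Artin reciprocity does for an algebraic number.

Varying the weight only produces $\log_p(z\bar z)$, and thus only the norm of $J[x]$ to $\Q_p$. To produce $\log_p(z/\bar z)$ one would need an anticyclotomic $\Z_p$-extension of $E$, and Leopoldt's conjecture predicts that there is none. We therefore deform modulo $p^k$ and allow ramification at Taylor--Wiles primes. This requires the Kudla--Millson lift of cycles with torsion coefficients. Leopoldt's conjecture is not used.

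\begin{rmk}
The general strategy is that of \cite{DPV}. Daas \cite{Da} applied it, with $p$ split in $F$, to CM values of $p$-adic theta functions. Darmon, Lauder and Rotger \cite{DLR} found logarithms of algebraic numbers in deformations of real dihedral forms, and Darmon and Vonk have announced the use of such deformations for heights of real quadratic divisors. The local derivatives of Section \ref{seesaw} are of the kind studied in \cite{KRY}. Patching at a point of characteristic zero with bounded errors goes back to Kisin and Pan; see \cite{NT}.
\end{rmk}

\begin{rmk}
Theorem \ref{main} does not settle the whole conjecture of \cite{DGL}. We do not treat cocycles that violate \eqref{bor}, small special points, or primes $p$ ramified in $E$, and we lose roots of unity. In signature $(3,1)$ the last step of the proof fails, because the relevant eigenspaces of units are nonzero. In higher dimension the parity argument of Lemma \ref{Binv} is not available.
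\end{rmk}

\subsection{Generation of ring class fields}
In Section \ref{alg} we use the factorization to show that the values are far from trivial.

\begin{cor}\label{gen}
Fix $x$ as in Theorem \ref{main}, and let $L$ and the $p$-adic Borcherds product $J$ vary. The field generated over $E$ by the numbers $J[x]$ contains every ring class field of $E/F$ that has conductor prime to $p$ and is CM or totally real.
\end{cor}

\subsection{Example}
Take $F=\Q(\sqrt5)$, $E=F\big(\sqrt{7+2\sqrt5}\big)$ and $\alpha=1/\sqrt5$. Then $V$ is isotropic of discriminant $29$, so that $G(\Q)=\SL_2(\Q(\sqrt{29}))$. The prime $p=59$ splits in $F$ and both factors are inert in $E$. Hence $2$-cocycles for congruence subgroups of $\SL_2(\cO_{\Q(\sqrt{29})}[1/59])$ generate the CM ring class fields of conductor prime to $59$ of the non-Galois field $E$.

\section{Kudla--Millson lift with torsion coefficients}

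We fix an isomorphism $\C_p\simeq\C$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_{p^2}$. Many statements below depend on a modulus $p^k$ and on auxiliary primes. We say that such a statement holds \emph{up to a bounded factor} if it holds after multiplication by a power of $p$ independent of both.

\subsection{The torus}\label{torus}
Let $\eta$ be the quadratic character of $E/F$. Since $T$ fixes a point of $X_p$, the group $T(\Q_p)$ is compact, so the primes of $F$ above $p$ are inert in $E$. Since $V_p$ has square discriminant there are two of them, $\fp_1$ and $\fp_2$. Since $V_p$ is isotropic,
\begin{equation}\label{parity}
\ord_{\fp_1}\alpha\equiv\ord_{\fp_2}\alpha\pmod 2.
\end{equation}
Let $\phi$ be the characteristic function of the lattice $\{z\in V_p:\alpha z\bar z\in\cO_F\otimes\Z_p\}$.

After shrinking, we may assume that $\Gamma=G(\Q)\cap K^p$ with $K^p=\prod K_\ell$ neat. Choose an even $N\geq5$, prime to $p$ and divisible by the level of $L_\circ$, such that $K_\ell=\Spin(L_\ell)$ for $\ell\nmid pN$. Let $\Gamma_\circ\subset\Gamma$ be the stabilizer of $L_\circ$ and $\phi$.

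We also need a companion space. Choose a totally positive $\delta\in F$ with $\eta_v(\delta)=-1$ exactly at $\fp_1$ and $\fp_2$, and a finite id\`ele $b$ of $E$ away from $p$ with $b\bar b=\delta$. Let $V^*$ be the space defined by $\alpha\delta$, with the lattice $L^*=b^{-1}L$. It satisfies the same hypotheses as $V$ and has the same discriminant module. Let $x^*$ be its special point for an embedding that induces $\fp_2$. We fix groups as above for $V^*$ and mark all its objects with a star.

By Chevalley's theorem \cite{Ch}, every subgroup of finite index in a unit group contains a congruence subgroup of modulus prime to $p$. So there is a compact open subgroup $K_T=T(\Q_p)K_T^p$ of $T(\A_f)$ with the following properties:
\begin{itemize}
\item[--] $K_T^p$ fixes every $\beta$ and normalizes $K^p$ and $K^{*p}$;
\item[--] $U=T(\Q)\cap K_T$ is totally positive and lies in $\Gamma_\circ$ and $\Gamma_\circ^*$.
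\end{itemize}
Let $H$ be the ring class field for which $\rec(z)\mapsto z/\bar z$ identifies $\Gal(H/E)$ with $T(\Q)\backslash T(\A)/T(\R)^+K_T$. The primes above $p$ split completely in $H/E$. Let $\cR\subset T(\A_f^p)$ be a set of representatives of $T(\Q)\backslash T(\A_f)/K_T$ containing $1$, each trivial at almost all places. For $t\in T(\A_f^p)$, a subscript $t$ marks the objects attached to $t^{-1}L$ and $t^{-1}K^pt$. We identify the discriminant modules by means of $t$. All the groups $\Gamma_{\circ,t}$ contain $U$.

\subsection{Generating series}
Let $P_*$ be a free resolution of $\Z$ over the group $\SO_V(\Q)$. Map it equivariantly to smooth chains on $X_\infty$ that are transverse to all $\Delta_{v,\infty}$. For $\sigma\in P_2$ let $\kappa(\sigma,v)$ be the intersection number with $\Delta_{v,\infty}$. For a chain $Y=\sum\sigma_i\otimes f_i$ whose coefficients are functions on $V\smallsetminus\{0\}$, define a series $\Theta(Y)$ by
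\[
\Theta(Y)(m,\beta)=\sum_i\ \sum_{v\in\beta,\ Q(v)=m}\kappa(\sigma_i,v)f_i(v).
\]
As always, $m$ is positive and $p$-integral. The vectors that contribute are bounded in $V_\R$, so the sum is finite if the $f_i$ have bounded support in $V_p$. The map $\Theta$ kills boundaries and factors through the $\Gamma$-coinvariants. A \emph{$\Gamma$-cycle} is a chain whose boundary vanishes in the coinvariants.

Choose a real place of $E$ above each real place of $F$, and let $\sgn(z)$ be the product of the signs of $z$ at these two places. For $\gamma\in T(\Q)$ we have $\kappa(\gamma\sigma,\gamma v)=\sgn(\gamma)\kappa(\sigma,v)$. The flat of $T$ meets $\Delta_{z,\infty}$ exactly when $\alpha z\bar z$ is totally positive. It then does so in one point, with sign $\sgn(z)$ for a suitable orientation; compare \cite[\S3]{Br}. Let $C\in P_2$ represent the corresponding generator of $H_2(U,\Z)$. For $U$-invariant $f$ we obtain
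\begin{equation}\label{toric}
\Theta(C\otimes f)(m,\beta)=\sum_{\substack{z\in U\backslash\beta,\ \alpha z\bar z\gg0\\ Q(z)=m}}\sgn(z)f(z).
\end{equation}

Let $\Sigma$ be a finite set of primes containing $p$ and no divisor of $N$. Let $\Gamma_\Sigma$ be the group defined by the $K_\ell$ for $\ell\notin\Sigma$. If the $f_i$ are Schwartz functions on $V_\Sigma=\prod_{\ell\in\Sigma}V_\ell$, we define $\Theta(Y)$ by summing over $\beta+L_\circ[1/\Sigma]$. For $a\in\Z_p^\times$ put $a^*f(v)=f(av)$, where $a$ acts on the component at $p$.

\subsection{Modular forms modulo $p^k$}
For $M\geq5$ prime to $p$, let $\VV_k(M)$ be Katz's ring of functions on the Igusa tower of level $\Gamma(M)$ over $\overline\Z_p/p^k$, cusps included. We use the following facts from \cite{Ka} and \cite[Ch.~3]{Hi2}.
\begin{itemize}
\item[--] The $q$-expansion at $\infty$ is injective. There are commuting actions of $\SL_2(\Z/M)$ and $\Z_p^\times$. For $j$ sufficiently divisible, $U_p^j$ commutes with both.
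\item[--] A classical form of weight $w$ on $\Gamma(M)\cap\Gamma_1(p^j)$ with integral $q$-expansion defines an element of $\VV_k(M)$. On it, $a\in\Z_p^\times$ acts by $a^w$ times the diamond operator.
\item[--] An ordinary element of weight two of $\varprojlim\VV_k(M)$ is a classical form on $\Gamma(M)\cap\Gamma_0(p)$.
\end{itemize}
Let $[a]$ be $a^{-2}$ times the action of $a$. A series modulo $p^k$ is called \emph{modular of level $\Sigma$} if its components lie in $\VV_k(NM)$, for some $M$ composed of primes of $\Sigma\smallsetminus\{p\}$, and it transforms by $\omega_L$ under $\SL_2(\Z/N)$. This transformation law and all identities involving $[a]$ are understood modulo constants.

\begin{lem}\label{descent}
Let $\Phi$ be a series over $\cO$ with $\Phi(p^2m,p\beta)=\Phi(m,\beta)$. Suppose that, for every $k$, its reduction is modular of two levels $\Sigma,\Sigma'$ with $\Sigma\cap\Sigma'=\{p\}$, and is fixed by all $[a]$. Then $\Phi$ lies in $M_2(\Gamma_0(p),\omega_L)$ after adding a constant term.
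\end{lem}

\begin{proof}
Viewed in $\VV_k(NMM')$, each component is invariant under $\SL_2(\Z/M)$ and $\SL_2(\Z/M')$. So it lies in $\VV_k(N)$ for all $k$. The map $a\mapsto([a]-1)\Phi$ is a cocycle with values in the constants, on which $\Z_p^\times$ acts by the nontrivial character $a^{-2}$. After inverting $p$ it is a coboundary, so a constant term can be added to make $\Phi$ of weight two. The error in the transformation law is then a constant of weight two, hence zero. Finally $\Phi$ is fixed by a power of $U_p$, so it is ordinary and therefore classical.
\end{proof}

\subsection{Torsion cycles}
We lift torsion cycles to characteristic zero after enlarging $V$.

\begin{lem}\label{perfect}
Let $\ell$ be odd and let $\Lambda$ be a unimodular $\Z_\ell$-lattice of rank $28$. The stabilizer in $\Spin(\Lambda)$ of a coset of $\ell^j\Lambda$ in $\Lambda[1/\ell]$ has no nontrivial character of finite order with open kernel.
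\end{lem}

\begin{proof}
After scaling, the coset is $w+\ell^j\Lambda$ with $w$ primitive and $j\geq0$. By Witt's theorem we can write $\Lambda=\langle e,f\rangle\perp\Lambda_1$, where $w$ lies in the hyperbolic plane $\langle e,f\rangle$. The stabilizer scheme of $w$ is smooth. Thus the reduction of our group is $\Spin_{28}(\F_\ell)$, $\Spin_{27}(\F_\ell)$ or $\Spin_{26}(\F_\ell)\ltimes\F_\ell^{26}$, and these are perfect.

The other quotients of the congruence filtration are $\wedge^2\bar\Lambda_1\oplus\bar\Lambda_1$ or $\wedge^2\bar\Lambda$. The first has no nonzero linear form invariant under $\Spin(\bar\Lambda_1)$. On the second, such forms are multiples of the pairing with $e\wedge f$, and our group does not preserve the plane $\langle e,f\rangle$ modulo $\ell$. A character is therefore trivial, by descending induction along the filtration.
\end{proof}

\begin{prop}\label{lift}
Let $Y$ be a $\Gamma_\Sigma$-cycle of degree two with coefficients in $\cS(V_\Sigma,\cO/p^k)$. Assume one of the following:
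\begin{enumerate}
\item[(a)] its Bockstein class in $H_1(\Gamma_\Sigma,\cS(V_\Sigma,\cO))$ comes from $\Gamma_\circ$;
\item[(b)] $\Sigma=\{p\}$ and the coefficients vanish near $0$.
\end{enumerate}
Then, up to a bounded factor independent of $Y$, the series $\Theta(Y)$ is modular of level $\Sigma$ and $[a]\Theta(Y)=\Theta(a^*Y)$.
\end{prop}

\begin{proof}
We first show that (b) implies (a). Put $\cS_0=\cS(V_p\smallsetminus\{0\},\cO)$ and let $\Gamma_1\subset\Gamma$ be arithmetic. The group $H_0(\Gamma_1,\cS_0)$ is torsion free, because $\cS_0$ is a union of permutation modules. It is also divisible by $p$. Indeed, a compact open set $\Omega\subset V_p\smallsetminus\{0\}$ is stable under an open pro-$p$ subgroup of the closure of $\Gamma_1$. This subgroup fixes no vector of $\Omega$, so for large $j$ its orbits on the cosets of $p^jL_\circ$ in $\Omega$ have size divisible by $p$. The resolution of $\Z$ by the modules $\Z[(\Gamma/\Gamma_\circ)^{i+1}]$ gives a spectral sequence, and an exact sequence
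\[
H_1(\Gamma_\circ,\cS_0)\longrightarrow H_1(\Gamma,\cS_0)\longrightarrow E^2_{1,0}.
\]
The terms $E^1_{i,0}$ are sums of groups $H_0(\Gamma_1,\cS_0)$, so $E^2_{1,0}$ is a $\Q_p$-vector space. Hence torsion classes come from $\Gamma_\circ$.

Assume (a). As in Borcherds' embedding trick \cite{Bo}, let $L_0$ be $E_8^3$ or the Leech lattice, and put $L'=L_\circ\oplus L_0$. Let $\Gamma'_\circ$ and $\Gamma'_\Sigma$ be the discriminant kernels in the spin groups of $L'$ and $L'[1/\Sigma]$. The group $H_1(\Gamma'_\circ,\cS(V'_\Sigma,\cO))$ is a direct limit of sums of abelianized stabilizers of cosets. The congruence kernel of $\Spin_{V'}$ is finite \cite{Kn}. By strong approximation and Lemma \ref{perfect}, only this kernel and the primes dividing $N$ contribute to the abelianizations. So a fixed $p^e$ kills this homology group. It follows that $p^eY\otimes\mathbf 1_{L_0}$ is homologous to the reduction of a $\Gamma'_\Sigma$-cycle $Y'$ over $\cO$.

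Multiply $Y'$ by the characteristic function of $\{Q(v)\in\Z_p\}$ and integrate the Kudla--Millson theta form \cite{KM} over it. The integral has weight $14$ and transforms by $\omega_L$ on some $\Gamma(M)\cap\Gamma_1(p^j)$. The diamond operator of $a$ replaces $Y'$ by $a^*Y'$. For $v\neq0$, the Kudla--Millson form differs from the current of $\Delta_{v,\infty}$ by the derivative of an equivariant, rapidly decreasing current \cite[\S4]{BF}; here $\Delta_{v,\infty}$ is empty if $Q(v)\leq0$. Since $Y'$ is a cycle, Stokes' theorem shows that the integral is the holomorphic series $\Theta^+(Y')$. By this we mean $\Theta(Y')$ together with a constant term, given by the Euler class of the tautological plane bundle. All its coefficients lie in $\cO$.

For $v\neq0$ the cycle of $(v,v_0)\in V'$ meets $X_\infty$ in $\Delta_{v,\infty}$. The vectors $(0,v_0)$ are $G$-invariant and contribute the Euler class. Therefore
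\[
\Theta^+(Y')\equiv p^e\,\Theta^+(Y)\,\theta_{L_0}\pmod{p^k}.
\]
The two series $\theta_{L_0}$ are $E_4^3$ and $E_4^3-720\Delta$. Since $E_4$ and $\Delta$ have no common zero, they generate the unit ideal of $\VV_k(NM)$. So the components of $720p^e\Theta^+(Y)$ lie in $\VV_k(NM)$. The transformation laws follow by cancelling $E_4^3$, which is not a zero divisor.
\end{proof}

\section{A generating series of special values}

In this section $\lg$ is either $\log_p$, with $\log_pp=0$, or $\ord_p$. In the first case we use continuous functions and coefficients in $\cO[1/p]$. In the second we use locally constant functions and coefficients in $\Q$. For $y=\gamma x$ put $\lg_y(v)=\lg\langle v,\gamma\tilde x\rangle$. This function is well defined up to a constant. It makes sense on $V\smallsetminus\{0\}$ and near the cone of nonzero isotropic vectors in $V_p$.

\subsection{A Jensen formula}
Write $V_p=\Q_p^2\otimes\Q_p^2$ with $\langle a\otimes b,a'\otimes b'\rangle=\det(a,a')\det(b,b')$. The quadric in $\PP(V_p)$ is then $\PP^1(\Q_p)^2$. Let $\cF$ be the $\Gamma$-module of pairs consisting of a finite sum $\sum n_y[y]$ of points of $\Gamma x$ and a function
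\[
f=\sum n_y\lg_y+f_0.
\]
Here $f_0$ is a function on $\PP(V_p)$ whose restriction to the quadric is a sum of two functions of one variable. We denote the pair by $f$ and put $\deg f=\sum n_y$. On the cone we can write $f(a\otimes b)=f_1(a)+f_2(b)$, where $f_i(ta)=f_i(a)+\deg f\cdot\lg t$.

Let $\cF_0$ consist of the $f$ of degree zero that vanish on the cone. Let $\St_i$ be the functions on the $i$-th factor $\PP^1(\Q_p)$ modulo constants. Then $\cF/\cF_0$ has a filtration whose successive quotients are the constants, $\St_1\oplus\St_2$, and the line given by the degree.

\begin{lem}\label{jensen}
There is a $\Gamma$-invariant pairing $\{\,,\}\colon\cM^\times\times\cF\to\C_p$ that vanishes on constant $f$, satisfies $\{g,\lg_y\}=\lg g(y)$, and is given on $\cF_0$ by
\[
\{g,f\}=\sum n_vf(v),\qquad\text{where }\dv g=\sum n_v\Delta_{v,p}.
\]
\end{lem}

\begin{proof}
A sum of divisors $\Delta_{v,p}$ is locally finite exactly when the lines of the $v$ accumulate only on the quadric. So the series converges. Call $g$ \emph{elementary} if it is a finite product
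\[
g=g_0\prod\langle v,z_1\otimes z_2\rangle^{n_v}\prod\det(a,z_1)^{n_a}\prod\det(b,z_2)^{n_b}
\]
of degree zero in $z_1$ and in $z_2$, with $g_0\in\C_p^\times$ and $a,b\in\Q_p^2$. For such $g$ put
\[
\{g,f\}=\deg f\cdot\lg g_0+\sum n_vf(v)+\sum n_af_1(a)+\sum n_bf_2(b).
\]
This is well defined and has the required properties.

Every $g\in\cM^\times$ admits elementary $g_n$ with $g/g_n\to1$ uniformly on affinoids. Indeed, after division by an elementary function, $g$ is invertible on the square of the $n$-th standard affinoid of $\cH_p$. By a lemma of van der Put \cite[Lemma 1.1 and Corollary 1.2]{GS}, it is there an elementary function times a unit $g'$ with $|g'-1|<1$. By the Schwarz lemma, $g'$ is constant modulo $p^{n-j}$ on the square of the $j$-th affinoid.

We put $\{g,f\}=\lim\{g_n,f\}$. To justify this, we must show that $\{g_n,f\}\to0$ whenever elementary $g_n$ tend to $1$. This is clear for $f=\lg_y$, so let $f=f_0$. The vectors $v$ occurring in $g_n$ approach the quadric uniformly. Replace each of them by a nearby $a\otimes b$. This changes $g_n$ by a factor tending to $1$, and $\{g_n,f\}$ by a term tending to $0$. Now $g_n$ is a product of two functions of one variable, each tending to $1$ after scaling. For large $n$, each has as many zeros as poles in any given compact open subset of $\PP^1(\Q_p)$. The claim follows from the uniform continuity of $f_1$ and $f_2$. The stated properties pass to the limit.
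\end{proof}

\subsection{Vanishing of homology}
The assumption on the discriminant enters here.

\begin{lem}\label{vanish}
We have $H_1(\Gamma_\circ,\Q)=0$ and $H_2(\Gamma,\St_i)=0$. The map $H_2(\Gamma_\circ,\Q)\to H_2(\Gamma,\Q)$ is surjective and kills $C$.
\end{lem}

\begin{proof}
Put $\mathbf H^j=\varinjlim H^j(\Gamma\cap K_p,\C)$, where $K_p$ runs over the compact open subgroups of $G(\Q_p)=\SL_2(\Q_p)^2$. The lattices $\Gamma\cap K_p$ are irreducible. By \cite{MS,Ha} we have $\mathbf H^0=\C$ and $\mathbf H^1=0$. Moreover, $\mathbf H^2$ is the direct sum of the span of the two invariant area forms and of spaces of cusp forms and Eisenstein series of weight $(\pm2,\pm2)$. By strong approximation, the latter spaces have no nonzero vector fixed by a factor $\SL_2(\Q_p)$.

For a smooth representation $\pi$, Frobenius reciprocity gives a spectral sequence
\[
\Ext^i_{G(\Q_p)}(\pi,\mathbf H^j)\Longrightarrow H_{i+j}(\Gamma,\pi)^\vee;
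\]
compare \cite{BFG}. For $\SL_2(\Q_p)$ we have $\Ext^2=0$ and $\Ext^1(\C,\C)=0$. So if $\pi$ is trivial or a smooth $\St_i$, then $H_2(\Gamma,\pi)^\vee$ embeds in $\Hom(\pi,\mathbf H^2)$. For $\St_i$ this is zero. For trivial $\pi$ it is spanned by the area forms, which vanish on flats.

It remains to treat the continuous $\St_i$. The smooth module $\St_i(\Z)$ is resolved by the vertices and edges of a tree, whose stabilizers are of type $FP_\infty$ by Borel--Serre. So its homology is finitely generated. Since $\Gamma$ is also of type $FP_\infty$, this homology commutes with $p$-adic completion.
\end{proof}

\subsection{The series}
We can now express the values of all cocycles by a single series.

\begin{prop}\label{series}
There are a chain $A$ with constant coefficients and a series $\cG$ with bounded coefficients, rational if $\lg=\ord_p$, such that:
\begin{enumerate}
\item $\cG(p^2m,p\beta)=\cG(m,\beta)$;
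\item $\lg J[x]=\langle c,\cG\rangle$ for every $J$ satisfying \eqref{div};
\item $\Xi=\phi\cdot(C\otimes\lg_x+A)$ is a $\Gamma_\circ$-cycle;
\item for each $k$ and all sufficiently divisible $j$, the series $U_p^j(\Theta(\Xi)-\cG)$ is modular of level $\{p\}$ modulo $p^k$, and $[a]-1$ sends it to $\lg(a)\,U_p^j\Theta(C\otimes\phi)$, up to a bounded factor.
\end{enumerate}
\end{prop}

\begin{proof}
The group $U$ changes $\lg_x$ by constants. So the boundary of $C\otimes\lg_x$ has constant coefficients in the $U$-coinvariants. By Lemma \ref{vanish}, some $A$ makes $C\otimes\lg_x+A$ a $\Gamma_\circ$-cycle. By the same lemma, its class in $H_2(\Gamma,\cF/\cF_0)$ comes from the constants, and we can make it vanish by adding a $\Gamma_\circ$-cycle to $A$. Thus in $P_2\otimes\cF$ we have
\begin{equation}\label{homol}
C\otimes\lg_x+A=Z+\partial W+\sum_i(\gamma_i-1)Y_i,
\end{equation}
where $Z$ is a $\Gamma$-cycle with coefficients in $\cF_0$. Put $\cG=\Theta(Z)$. Functions in $\cF_0$ are bounded, invariant under scaling and tend to zero at the quadric. This gives convergence and (1). Pairing \eqref{homol} with $J$ and using Lemma \ref{jensen} gives (2).

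Scale \eqref{homol} so that all its terms are integral. Let $\phi_j$ be the product of $\phi$ and the characteristic function of $\{Q(v)\in p^j\Z_p\}$. For fixed $\gamma\in\Gamma$, the support of $\gamma^{-1}\phi_j-\phi_j$ is compact in $V_p\smallsetminus\{0\}$ and approaches the cone as $j$ grows. Hence, for $f\in\cF$ and large $j$, the function $(\gamma^{-1}\phi_j-\phi_j)f$ is a Schwartz function modulo $p^k$. It is zero modulo $p^k$ if $f\in\cF_0$.

In particular $\phi_jZ$ is a $\Gamma$-cycle modulo $p^k$. Its series agrees with $\cG$ modulo $p^k$ at the indices divisible by $p^j$, because the omitted vectors are close to the quadric. Multiplying \eqref{homol} by $\phi_j$ gives, in the coinvariants,
\[
\phi_j\Xi=\phi_jZ+\partial(\phi_jW)+Y,\qquad Y=\sum_i(\gamma_i^{-1}\phi_j-\phi_j)Y_i.
\]
So $Y$ is a cycle as in Proposition \ref{lift}(b), and $U_p^j(\Theta(\Xi)-\cG)=U_p^j\Theta(Y)$. Finally, $a^*$ fixes $Z$, $A$ and $\phi_j$, and adds $\lg(a)$ to $\lg_x$. Therefore $\Theta(a^*Y)-\Theta(Y)=\lg(a)\Theta(C\otimes\phi_j)$, and (4) follows.
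\end{proof}

We extend $A$, $\Xi$ and $\cG$ linearly to combinations $\lg$ of $\log_p$ and $\ord_p$. Applying the proposition to each $t\in\cR$ gives $\Xi_t$ and $\cG_t$. Applying it to $x^*$ and $\ord_p$ gives $\Xi_t^*$ and $\cG_t^*$.

For $\gamma\in T(\Q)$ we have $\gamma\lg_x=\lg_x-\lg\iota(\gamma)$, and $\gamma C$ is homologous to $C$ as a $U$-cycle. So $\gamma\Xi_t$ is homologous to a cycle of the same shape for the lattice $\gamma t^{-1}L$, with no new denominators. This defines $\Xi_t$ for all $t\in T(\A_f^p)/K_T^p$. The denominators are bounded, and
\begin{equation}\label{transport}
\Theta_{\gamma t}(\Xi_{\gamma t})=\sgn(\gamma)\,\Theta_t(\Xi_t).
\end{equation}

\section{Deformations of the Hilbert modular form}

\subsection{The Galois representation}
A character $\chi$ of $T(\Q)\backslash T(\A)/K_T$ is \emph{odd} if $\chi_\infty=\sgn$. There are $|\cR|$ odd characters, and we fix one. Then $\psi(z)=\chi(z/\bar z)$ is a totally odd character of $\Gal(H/E)$.

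We extend $\chi$ to a finite order id\`ele class character $\tilde\chi$ of $E$, unramified at $p$, with $\tilde\chi_\infty=\sgn$. To see that this is possible, suppose that $t\in T(\A)$ equals $\gamma z_\infty y$, with $\gamma\in E^\times$ and $y$ in a deep congruence subgroup of modulus prime to $p$. By Chevalley's theorem, $\gamma\bar\gamma=\gamma_0^2$ for a totally positive unit $\gamma_0$ of $F$ with $\gamma_0y\in K_T$. As $\gamma/\gamma_0\in T(\Q)$, we get $\chi(t)=\sgn(z_\infty)$, which is the required compatibility.

Let $\rho$ be the representation of $G_F$ induced from $\tilde\chi$. It is totally odd and belongs to a cuspidal theta series of weight one. Its reduction is absolutely irreducible, because $\psi$ takes the value $-1$ and $p$ is odd. We use a basis in which $G_E$ acts diagonally with first entry $\tilde\chi$.

Let $v$ be a finite place of $F$ that does not split in $E$, with $\chi_v=1$. For example, $v$ may be $\fp_1$ or $\fp_2$. Choose $\mu_v$ with $\tilde\chi_v(z)=\mu_v(z\bar z)$, so that $\rho_v=\mu_v\oplus\mu_v\eta_v$. Fix a place $w$ of $\Qb$ above $v$. Elements $g\notin G_E$ of its decomposition group act by
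\[
\mu_v(g)\begin{pmatrix}0&a_w\\a_w^{-1}&0\end{pmatrix}.
\]
Above $\fp_1$ we take the place $w_0$ of $\iota$, and we scale the basis so that $a_{w_0}=1$. All $a_w$ are then roots of unity. We write $\mu_i$ for $\mu_{\fp_i}$, and similarly for other local objects.

A deformation $(1+\epsilon\xi)\rho$ of fixed determinant over $(\cO/p^k)[\epsilon]$ is given by a class $\xi\in H^1(F,\operatorname{ad}^0\rho/p^k)$. On $G_E$ write $\xi=\left(\begin{smallmatrix}\lambda&*\\\zeta&-\lambda\end{smallmatrix}\right)$. By Shapiro's lemma, $\xi$ amounts to the pair $(\lambda,\zeta)$. Here $\zeta\in H^1(E,(\cO/p^k)(\psi^{-1}))$, and $\lambda$ is an additive id\`ele class character of $E$ with $\lambda(\bar z)=-\lambda(z)$. Such $\lambda$ correspond, by restriction, to the characters of $T(\Q)\backslash T(\A)$.

At a place $v$ as above, conjugate by $\operatorname{diag}(1,a_w)$. Then $\xi$ restricts to the homomorphism
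\[
E_v^\times\ni z\longmapsto\begin{pmatrix}\lambda(z)&a_w\zeta(\bar z)\\a_w\zeta(z)&-\lambda(z)\end{pmatrix},
\]
and the eigenvectors of $\rho_v$ are $(1,\pm1)$. In this eigenbasis we read off two facts. First, the deformation has the same trace as $\mu_v(1+\epsilon s_v)\oplus\mu_v\eta_v(1-\epsilon s_v)$, where
\begin{equation}\label{sv}
s_v(z\bar z)=\tfrac12a_w\zeta(z\bar z).
\end{equation}
Second, it has a quotient character lifting $\mu_v$ if and only if
\begin{equation}\label{ordcond}
\lambda(z)=\tfrac12a_w\zeta(\bar z/z)\qquad\text{for } z\in E_v^\times.
\end{equation}
That character is then $\mu_v(1+\epsilon s_v)$.

\subsection{Auxiliary primes}
Let $S$ be the set of places of $F$ above a finite set of rational primes that includes the divisors of $pN$. We take it so large that $\cR\subset T_S=\prod_{v\in S}T_v$ and that, outside $S$, the field $E$ is unramified, $\alpha,\delta,b$ are units, $L$ agrees with $\cO_E$ and $K_T$ is maximal. Let $U_S$ be the group of $S$-units in $T(\Q)$ and $r$ its rank. Then $r-2$ places of $S$ split in $E$.

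\begin{lem}\label{TW}
For every $n$ there is a set $\cQ_n$ of $r$ primes $\fl$ of $F$ of degree one, above distinct rational primes $\ell\equiv1\bmod p^n$ avoiding any given finite set, such that:
\begin{enumerate}
\item each $\fl$ splits in $E$, and $\psi=-1$ on the primes above it;
\item for $k\leq n$, each continuous homomorphism $T_S\to\cO/p^k$ extends uniquely to a character of $T(\Q)\backslash T(\A)$ unramified outside $S\cup\cQ_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\mu_p\not\subset E$, an element of $E^\times$ that becomes a $p$-th power in an abelian extension is already one in $E$. So the $p^n$-th roots of $U_S$ generate an extension of $H(\mu_{p^n})$ with group $(\Z/p^n)^r$. Also $H$ and $E(\mu_{p^n})$ are linearly disjoint over $E$, as one sees at $\fp_1$. By Chebotarev's theorem we find primes satisfying (1) for which $U_S/p^n\to\prod_\fl\F_\ell^\times/p^n$ is an isomorphism. This gives (2), because $T(\Q)\backslash T(\A_f)$ is the quotient of $T_S\prod_{v\notin S}T(\cO_v)$ by $U_S$.
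\end{proof}

We choose the $\cQ_n$ outside $S$ and above pairwise disjoint sets of rational primes.

Since $\psi$ is totally odd, it does not occur in $\cO_H^\times\otimes\Qb$. By class field theory there is an additive id\`ele class character $\zeta$ of $H$, with values in $\cO$, such that $\zeta(gy)=\psi(g)^{-1}\zeta(y)$ for $g\in\Gal(H/E)$. We can take it unramified away from $\fp_1$, with component
\begin{equation}\label{lg}
\lg=p^e\log_p+\,e'\ord_p\qquad(e\geq0,\ e'\in\cO)
\end{equation}
on $H_{w_0}^\times=\Q_{p^2}^\times$. From now on $\lg$ denotes this homomorphism. After multiplication by a power of $p$, the character $\zeta$ comes from $H^1(G_{E,S},\cO(\psi^{-1}))$. We may also assume that this class is trivial at the non-split places with $\chi_v\neq1$, where the local cohomology is finite.

For $k\leq n$, let $\lambda$ be the character of Lemma \ref{TW} that equals $-\lg$ on $T_{\fp_1}$ and is trivial at the other places of $S$. The pair $(\lambda,\zeta)$ satisfies \eqref{ordcond} at $\fp_1$, and by \eqref{sv}
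\begin{equation}\label{key}
s_1(z\bar z)-\lambda_1(z)=\lg z,\qquad 2s_1(a)=\lg a\quad(a\in\Z_p^\times).
\end{equation}
At $\fp_2$ both sides of \eqref{ordcond} vanish. So the deformation has both quotients $\mu_2(1+\epsilon s_2)$ and $\mu_2\eta_2(1-\epsilon s_2)$. For $v\neq\fp_1$ the character $s_v$ is unramified, and its value on a uniformizer $\varpi_v$ is
\begin{equation}\label{frob}
s_v(\varpi_v)=a_w\,\zeta(w)/f(w/v).
\end{equation}
Here $\zeta(w)$ is the value of $\zeta$ on a uniformizer of $H_w$, and $f(w/v)$ is the residue degree of $H_w/F_v$.

\subsection{Modularity}
Consider one of the two refinements $(\mu_1,\mu_2)$ and $(\mu_1,\mu_2\eta_2)$. Let $R_\cQ$ classify the deformations $\brho$ of $\bar\rho$ that are unramified outside $S\cup\cQ$, have determinant $\det\rho$, and have quotient characters $\bmu_1,\bmu_2$ at $\fp_1,\fp_2$ lifting the refinement. Inertia at $p$ and at $\cQ$ makes it an algebra over
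\[
\Lambda_\cQ=\cO[[(1+p\Z_p)^2]][\Delta_\cQ],
\]
where $\Delta_\cQ$ is the $p$-part of $\prod_{\fl\in\cQ}\F_\ell^\times$.

For a nearly ordinary cuspidal representation $\pi$ of weight $(2,2)$, let $\rho_\pi$ be its Galois representation twisted by the inverse square root of the pro-$p$ part of the cyclotomic character. Let $M_\cQ$ be Hida's nearly ordinary module for the definite quaternion algebra over $F$ split at all finite places. We take a fixed sufficiently deep tame level at $S$, Taylor--Wiles level at $\cQ$, and the central character for which $\det\rho_\pi=\det\rho$. We localize at $\bar\rho$, the refinement and a Frobenius eigenvalue at each $\fl$. We use three standard facts.
\begin{itemize}
\item[(H1)] $R_\cQ$ acts on $M_\cQ$ through a quotient $\TT_\cQ$, which is an inverse limit of reduced finite flat $\cO$-algebras whose points are representations $\rho_\pi$. These satisfy local-global compatibility away from $p$.
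\item[(H2)] $M_\cQ$ is finite free over $\Lambda_\cQ$. The $\Delta_\cQ$-coinvariants of $M_\cQ$ and $R_\cQ$ are $M_\emptyset$ and $R_\emptyset$.
\item[(H3)] The point $\rho$ lies in the support of $M_\emptyset$.
\end{itemize}
For (H1) and (H2) see \cite{Hi1,Ta} and the account in \cite[\S2]{Al}. For (H3), the stabilized weight one form lies in a Hida family \cite[Theorem 3]{Wi}. Twist the family to have constant determinant. Its points of weight two are Zariski dense and occur in $M_\emptyset$ by the Jacquet--Langlands correspondence.

Write $\Der(R_\cQ)$ for the continuous $\cO$-derivations $R_\cQ\to\cO/p^k$ at $\rho$. For $\cQ=\cQ_n$, the pair $(\lambda,\zeta)$ defines derivations $d^+$ and $d^-$, one for each refinement.

\begin{prop}\label{modular}
For every $k$ there are infinitely many $n$ such that, up to a bounded factor, both $d^+$ and $d^-$ factor through their Hecke algebras $\TT_{\cQ_n}$.
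\end{prop}

\begin{proof}
We first bound $\Der(R_{\cQ_n})$ for $n\geq k$. Let $(\lambda',\zeta')$ be an element. The class $\zeta'$ is unramified at $\cQ_n$, since $\psi=-1$ there while $\ell\equiv1$. The $\psi^{-1}$-part of $G_{H,S}^{\mathrm{ab}}\widehat\otimes\cO$ is finitely generated of rank $4$. So the number of possible $\zeta'$ is at most a constant times $|\cO/p^k|^4$. By Lemma \ref{TW}, $\lambda'$ is determined by its restriction to $T_S$. Its components at $p$ are determined by \eqref{ordcond}. The remaining components are characters of a group whose pro-$p$ completion has rank $r-2$. Hence
\begin{equation}\label{upper}
|\Der(R_{\cQ_n})|\leq c_0\,|\cO/p^k|^{r+2},
\end{equation}
with $c_0$ independent of $k$ and $n$.

For a lower bound we patch. Write $\Lambda_{\cQ_n}$ as a quotient of $\Lambda_\infty=\cO[[y_1,\dots,y_{r+2}]]$, with the $y_i$ in the augmentation ideal and with kernel in the $n$-th power of the maximal ideal $\fm$. By (H2) we can write $\TT_{\cQ_n}=R_\infty/I_n$ with $R_\infty=\Lambda_\infty[[x_1,\dots,x_g]]$, where the $x_i$ lift fixed generators of $R_\emptyset$ vanishing at $\rho$. Then $I_n\subset\fP=(x,y)$.

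Choose bases of the $M_{\cQ_n}$ lifting a basis of $M_\emptyset$. Pass to a subsequence along which, for every $j$, the ideal $I_n+\fm_{R_\infty}^j$ and the matrices of the $x_i$ modulo $\fm^j$ are eventually constant. In the limit we obtain an ideal $I\subset\fP$ and an $R_\infty/I$-module $M_\infty$, finite free over $\Lambda_\infty$, with $M_\infty/\fP=M_\emptyset/\fP$. By (H3) its localization at $\fP$ is nonzero, and the $y_i$ form a regular sequence on it. So $(R_\infty/I)_\fP$ has dimension at least $r+2$. Thus $\fP/(\fP^2+I)$ has $\cO$-rank at least $r+2$.

For fixed $k$ and large $n$ in the subsequence we have $\fP^2+p^k\fP+I_n=\fP^2+p^k\fP+I$. Therefore $|\Der(\TT_{\cQ_n})|\geq|\cO/p^k|^{r+2}$. By \eqref{upper}, this subgroup has index at most $c_0$ in $\Der(R_{\cQ_n})$. Passing to a further subsequence handles the second refinement.
\end{proof}

Let $d$ be a derivation of $\TT_\cQ$. By (H1) it factors through a reduced finite flat quotient, where it lifts to an $\cO$-valued linear form. So there are finitely many $\pi$ and constants $c_\pi\in\Qb_p$ such that
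\begin{equation}\label{comb}
\sum_\pi c_\pi\,\pi(f)\in\cO,\qquad\sum_\pi c_\pi\,\pi(f)\equiv d(f)\pmod{p^k}\qquad\text{for all } f\in R_\cQ.
\end{equation}

\section{The deformed seesaw}\label{seesaw}

Fix $k$ and $\cQ=\cQ_n$ as in Proposition \ref{modular}. Let $\Sigma$ consist of $p$ and the primes below $\cQ$.

\subsection{Local Whittaker functions}
We normalize Kirillov models so that the spherical vector of an unramified parameter $\varrho$ is $y\mapsto\tr\operatorname{Sym}^{\ord y}\varrho(\Fr)$. Twisting $\varrho$ by a character multiplies the model by that character, compatibly with the action of $\SL_2(F_v)$. The Fourier coefficient at $\nu$ of a factorizable Hilbert cusp form is the product of its Kirillov functions at $\nu$. By the product formula, we may compute it with the twisted parameters $\rho_\pi$.

Choose rational Haar measures on the $T_v$ such that $K_T^p$, and $T(\cO_v)$ for $v\notin S$, have volume one. For $v\nmid p$ and $\varphi_v\in\cS(E_v)$ put
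\begin{equation}\label{theta}
K_v(\alpha z\bar z)=\int_{T_v}\varphi_v(tz)\tilde\chi(tz)\,dt,
\end{equation}
and $K_v(y)=0$ if $\eta_v(y/\alpha)=-1$. This defines an $\SL_2(F_v)$-equivariant map from the Weil representation to the Kirillov model of $\rho_v$ \cite[\S\S1--4]{JL}.

If $v$ does not split and $\chi_v=1$, let $\mathfrak d$ be the different of $F$ and put
\[
D_j(y)=|\varpi_v|^{-j}\int_{\alpha z\bar z\,\in\,y+\varpi_v^j\mathfrak d^{-1}}\varphi_v(z)\,dz\qquad(j\geq0).
\]
This is eventually constant in $j$. We normalize $dz$ so that the limit at $y=\alpha z\bar z$ is $\int\varphi_v(tz)dt$. If $\eta_v(y/\alpha)=-1$ the limit is zero, and we set $m_v(y)=\sum_jD_j(y)$. This number is rational when $\varphi_v$ is. In all other cases we set $m_v(y)=0$.

\begin{lem}\label{local}
Let $v\in S$ with $v\nmid p$. There are functions $\bK_v\colon F_v^\times\to R_\cQ$, defined up to a bounded factor and linear in $\varphi_v$, such that:
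\begin{enumerate}
\item at each point $\pi$ of \textup{(H1)}, the map $\varphi_v\mapsto\bK_v$ is an $\SL_2(\cO_v)$-equivariant map to the Kirillov model of $\rho_{\pi,v}$;
\item at $\rho$ the function $\bK_v$ specializes to $K_v$, and $d^\pm\bK_v(y)=2s_v(\varpi_v)\mu_v(y/\alpha)m_v(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
In each of three cases we choose an irreducible constituent $\sigma$ of $\rho_v$ and a family $K_X(y)$ of Laurent polynomials in $X$ with $K_1=K_v$.

If $\rho_v$ is irreducible, take $\sigma=\rho_v$ and $K_X=K_v$.

If $v$ splits and $\tilde\chi_v=(\mu,\mu')$, take $\sigma=\mu$ and $\rho_X=\mu X^{\ord}\oplus\mu'X^{-\ord}$. Define $K_X$ by \eqref{theta} for these two characters.

If $v$ does not split and $\chi_v=1$, take $\sigma=\mu_v$ and $\rho_X=\mu_vX^{\ord}\oplus\mu_v\eta_vX^{-\ord}$. Up to a constant, the Whittaker integral of the standard Siegel--Weil section of $\varphi_v$ is
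\[
K_X^0(y)=\mu_v(y/\alpha)X^{\ord y}(1-X^{-2})\sum_{j\geq0}D_j(y)X^{-2j}.
\]
This follows by writing the factor $\max(1,|\cdot|)^{-s}$ of the section as a combination of characteristic functions of balls, with $|\varpi_v|^s=X^{-2}$. Since $\rho_{1/X}\otimes\eta_v=\rho_X$, the function $K_X(y)=\frac12\big(K_X^0(y)+\eta_v(y/\alpha)K_{1/X}^0(y)\big)$ also lies in the model of $\rho_X$. Its derivative at $X=1$ is $2\mu_v(y/\alpha)m_v(y)$.

In all cases $\varphi_v\mapsto K_X$ is $\SL_2(\cO_v)$-equivariant, and the denominators of $K_X(y)$ are bounded in $y$.

The $\pi$ have bounded conductor at $v$, so inertia acts on all $\rho_{\pi,v}^{\mathrm{ss}}$ through a fixed finite quotient. Let $\mathcal I$ be a set of representatives of this quotient. Define a linear map on Laurent polynomials by
\[
\tau(X^j)=\frac1{|\mathcal I|}\sum_{i\in\mathcal I}\tr\sigma\big((i\Fr^j)^{-1}\big)\,\tr\brho(i\Fr^j).
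\]
The value of $\tau(f)$ at $\pi$ is the sum of $f(X)$ over the constituents $\sigma X^{\ord}$ of $\rho_{\pi,v}$. The determinant is fixed. So such a constituent forces $\rho_{\pi,v}^{\mathrm{ss}}=\rho_X$ in the last two cases, and $X=\pm1$ in the first.

Let $n_\sigma$ be the multiplicity of $\sigma$ in $\rho_v$. Choose a polynomial $P\equiv1/n_\sigma$ modulo $(X-1)^2$ with double zeros at the following points: $X=-1$; each $X\neq1$ for which $\sigma X^{\ord}$ occurs in $\rho_v$; and each $X$ for which the principal series of $\rho_X$ is reducible. None of these points is $1$, as $\rho_v$ has finite image. Then $\bK_v(y)=\tau(P(X)K_X(y))$ satisfies (1) and specializes to $K_v$.

In the first two cases $d^\pm$ kills all local traces, because $\lambda_v=0$ and $\zeta$ is either locally trivial or invisible in the trace. In the third case the deformed traces are those of $\rho_X$ at $X=1+\epsilon s_v(\varpi_v)$. This proves (2).
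\end{proof}

For $v\notin S\cup\cQ$ let $\bK_v$ be the spherical vector of $\brho$. If $v$ is inert, formula (2) of the lemma still holds, with $2m_v(y)=\ord y+1$ for odd $\ord y>0$. If $v$ splits, the deformed vector is \eqref{theta} for the character $\tilde\chi(1+\epsilon\lambda)$.

At $\fl\in\cQ$ the representation $\brho$ is a sum of two residually distinct characters. Hence
\[
\bK_\fl(y)=\tfrac12\tr\brho(y/\alpha)\,\mathbf 1_{\Z_\ell}(y)
\]
lies in the Kirillov model of every $\rho_\pi$. Write $E_\fl=\Q_\ell^2$ and $\lambda(z_1,z_2)=s(z_1)-s(z_2)$. Put
\[
\varphi_\fl=\tfrac12\big(\mathbf 1_{\Z_\ell\times\Z_\ell}-\mathbf 1_{\ell^{-1}\Z_\ell\times\ell\Z_\ell}\big),\qquad
h_\fl(z)=\begin{cases}-2s(z_2)&\text{on }\Z_\ell\times\Z_\ell^\times,\\ \ \ 2s(z_1)&\text{on }\ell^{-1}\Z_\ell^\times\times\ell\Z_\ell.\end{cases}
\]
These two sets make up the support of $\varphi_\fl$, and on them $\lambda-h_\fl=\pm s(z_1z_2)$. So the deformation of $\bK_\fl$ is the integral \eqref{theta} for $\varphi_\fl$, with $\tilde\chi$ replaced by $\tilde\chi\cdot(1+\epsilon(\lambda-h_\fl))$.

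Put $h=\sum h_\fl$. Let $\varphi_\cQ$ be the product of the $\varphi_\fl$ and of the standard functions at the conjugate primes. Let $\mathcal U$ be the set of the $2^r$ products of distinct elements $(\ell,\ell^{-1})\in T_\fl$. Then
\begin{equation}\label{phiQ}
\varphi_\cQ=2^{-r}\sum_{t'\in\mathcal U}\chi(t')\mathbf 1_{t'^{-1}L}.
\end{equation}
For $t\in\prod T(\cO_\fl)$ we have $h(tz)=h(z)+\lambda(t)$. Since $\lambda$ is trivial on $T(\Q)$, the function $\varphi_\cQ\cdot(\lg_x-h)$ is $U$-invariant modulo $p^k$.

\subsection{Fourier coefficients}
Let $\varphi_\beta$ be the characteristic function of the closure of $\beta$ in $V\otimes\A_f^p$. It is a finite sum of pure tensors, and products over $v$ below are extended by linearity. Define
\[
\bG_\beta=\sum_\nu\bmu_1(\nu/\alpha)\bmu_2(\nu/\alpha)\prod_{v\nmid p}\bK_v(\nu)\,q^\nu,
\]
where $\nu$ runs over the totally positive $p$-integral elements of $F$.

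At each $\pi$ this is a Hilbert cusp form of weight two, with the nearly ordinary vector at $p$. By equivariance, its diagonal restriction transforms by $\omega_L$ on some $\Gamma(M)\cap\Gamma_1(p^j)$. At $\fp_i$, the weight $a^2$ times the nebentypus equals $a\bmu_i(a)^2$, by our normalization of $\rho_\pi$. So $[a]$ acts on the restriction by $\bmu_1(a)^2\bmu_2(a)^2$.

Let $\vartheta+\epsilon\mathcal D$ be the diagonal restriction of the average of the two deformations of $\bG$ given by $d^+$ and $d^-$. By \eqref{comb} and \eqref{key}, up to a bounded factor,
\begin{equation}\label{hilbert}
\mathcal D\text{ is modular of level }\Sigma,\qquad([a]-1)\mathcal D=\lg(a)\,\vartheta.
\end{equation}

Let $\Diff(\nu)$ be the set of places where $\eta_v(\nu/\alpha)=-1$. It has even cardinality. The average of the two factors at $\fp_2$ is $\mu_2(\nu/\alpha)$ if $\fp_2\notin\Diff(\nu)$, and $\epsilon s_2(\nu/\alpha)\mu_2(\nu/\alpha)$ otherwise. Thus every place of $\Diff(\nu)$ other than $\fp_1$ contributes a factor $\epsilon$. Only three kinds of $\nu$ remain.

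\emph{The set $\Diff(\nu)$ is empty.} By Hasse's norm theorem $\nu=\alpha z\bar z$ with $z\in E^\times$. By the product formula for $\tilde\chi$ and $\lambda$, and by \eqref{key}, the coefficient at $\nu$ is
\[
\sgn(z)\int_{T(\A_f^p)}(\varphi_\beta\varphi_\cQ)(tz)\,\chi(t)\big(1+\epsilon(\lg_x(z)+\lambda(t)-h(tz))\big)\,dt.
\]
Here $\varphi_\cQ$ replaces the components of $\varphi_\beta$ at the auxiliary primes. The integrand is invariant under $K_T^p$, and $\lambda$ vanishes on $\cR$. Write $T(\A_f^p)$ as the disjoint union of the $\gamma tK_T^p$ with $t\in\cR$ and $\gamma\in T(\Q)/U$, and compare with \eqref{toric}. Modulo $\epsilon$ we recover the seesaw identity of \cite{Br},
\[
\vartheta=\sum_{t\in\cR}\chi(t)\,\Theta_t(C\otimes\phi).
\]
The contribution to $\mathcal D$ is
\[
\mathcal E=\sum_{t\in\cR}\chi(t)\,\Theta_t\big(C\otimes\phi\,\varphi_\cQ(\lg_x-h)\big).
\]

\emph{The set $\Diff(\nu)$ is $\{\fp_1,\fp_2\}$.} Now $\nu=\alpha\delta z\bar z$. Put $\varepsilon=\tilde\chi(b)\mu_1(\delta)\mu_2(\delta)$. The same computation for $V^*$ gives the contribution
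\[
\mathcal E^*=\varepsilon s_2(p)\sum_{t\in\cR}\chi(t)\,\Theta_t^*\big(C^*\otimes\phi^*(\ord_{\fp_2}\delta+2\ord_{\fp_2})\big).
\]

\emph{The set $\Diff(\nu)$ is $\{\fp_1,v\}$ with $v\nmid p$.} The coefficient vanishes unless $\chi_v=1$. It is then $\epsilon s_v(\varpi_v)b_\beta(\nu)$, where
\begin{equation}\label{bnu}
b_\beta(\nu)=2\,(\mu_1\mu_2\mu_v)(\nu/\alpha)\,m_v(\nu)\prod_{v'\nmid p,\ v'\neq v}K_{v'}(\nu).
\end{equation}
Let $B_v(m,\beta)$ be the finite sum of the $b_\beta(\nu)$ over these $\nu$ with trace $m$. Put $B=\sum_vs_v(\varpi_v)B_v$. This series has bounded coefficients in characteristic zero and does not depend on $k$ or $\cQ$. We have shown that
\begin{equation}\label{decomp}
\mathcal D=\mathcal E+\mathcal E^*+B.
\end{equation}

\begin{lem}\label{Binv}
We have $B(p^2m,p\beta)=B(m,\beta)$.
\end{lem}

\begin{proof}
If $\Diff(\nu)=\{\fp_1,v\}$, then by \eqref{parity} the valuations of $\nu$ at $\fp_1$ and $\fp_2$ have different parities. Their minimum is therefore $\ord_p\Tr\nu$. So $\nu\mapsto p^2\nu$ is a bijection between the indices of the two sums. Finally $b_{p\beta}(p^2\nu)=\tilde\chi_f(p)b_\beta(\nu)=b_\beta(\nu)$.
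\end{proof}

\subsection{Modularity of the generating series}
Put $\cG_\chi=\sum_{t\in\cR}\chi(t)\cG_t$, formed with the homomorphism \eqref{lg}. Put $\cG_\chi^*=\sum_{t\in\cR}\chi(t)\cG_t^*$.

\begin{thm}\label{modthm}
After adding a constant term, the series
\[
\Phi=\cG_\chi+2\varepsilon s_2(p)\,\cG_\chi^*+B
\]
lies in $M_2(\Gamma_0(p),\omega_L)$.
\end{thm}

\begin{proof}
We work modulo $p^k$ and up to a bounded factor. For $t\in\cR$ consider the $\Gamma_{\Sigma,t}$-cycle
\[
Y_t=2^{-r}\sum_{t'\in\mathcal U}\chi(t')\mathbf 1_{t'^{-1}L}\,\Xi_{tt'}-C\otimes\phi\,\varphi_\cQ(\lg_x-h).
\]
By \eqref{phiQ} the terms in $\lg_x$ cancel. So $Y_t$ has Schwartz coefficients, and they are fixed by $a^*$.

Lift $h$ to a locally constant $\cO$-valued function $\tilde h$. The $\Xi_{tt'}$ are cycles in characteristic zero. Hence the boundary of the lifted chain is $-\partial\big(C\otimes\phi\varphi_\cQ(\lg_x-\tilde h)\big)$. In the $U$-coinvariants this is a cycle with Schwartz coefficients, divisible by $p^k$. Thus the Bockstein class of $Y_t$ comes from $U$. By Proposition \ref{lift}(a), the series $\Theta_t(Y_t)$ is modular of level $\Sigma$ and fixed by $[a]$. By \eqref{transport},
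\[
\sum_{t\in\cR}\chi(t)\Theta_t(Y_t)=\sum_{t\in\cR}\chi(t)\Theta_t(\Xi_t)-\mathcal E.
\]

Similarly, $\mathcal E^*$ differs from $2\varepsilon s_2(p)\sum\chi(t)\Theta_t^*(\Xi_t^*)$ by the series of cycles in characteristic zero whose coefficients are multiples of $\phi^*$. This difference is again modular and fixed by $[a]$.

Now combine \eqref{decomp} with Proposition \ref{series}(4), noting that $\ord_p(a)=0$. For sufficiently divisible $j$, the series $U_p^j(\mathcal D-\Phi)$ is modular of level $\Sigma$, and $[a]-1$ sends it to $\lg(a)U_p^j\vartheta$. Subtracting this from \eqref{hilbert} shows that $U_p^j\Phi$ is modular of level $\Sigma$ and fixed by $[a]$. By Proposition \ref{series}(1) and Lemma \ref{Binv} we have $U_p^j\Phi=\Phi$.

The series $\Phi$ does not depend on $k$ or $\cQ$. For each $k$, Proposition \ref{modular} provides two disjoint choices of auxiliary primes. Lemma \ref{descent} therefore applies to a nonzero multiple of $\Phi$.
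\end{proof}

\section{Algebraicity and ring class fields}\label{alg}

\begin{proof}[Proof of Theorem \ref{main}]
Let $j_t$ and $o_t$ be the numbers $\langle c,\cG_t\rangle$ formed with $\log_p$ and with $\ord_p$. Then $o_t\in\Q$, and by Proposition \ref{series}
\[
j_1=\log_pJ[x],\qquad o_1=\ord_pJ[x].
\]
Fix an odd $\chi$. Put $n_v=\langle c,B_v\rangle$ for $v\nmid p$, and $n_{\fp_2}=2\varepsilon\langle c,\cG_\chi^*\rangle$. With $w$ the chosen place above $v$, define a divisor of $H$ with algebraic coefficients by
\begin{equation}\label{divB}
\fB=\sum_v\frac{a_wn_v}{f(w/v)}\sum_{g\in\Gal(H/E)}\psi(g)\,[gw].
\end{equation}
It lies in the $\psi^{-1}$-eigenspace. Theorem \ref{modthm} and \eqref{bor} give $\langle c,\Phi\rangle=0$. By \eqref{frob} this reads
\begin{equation}\label{recip}
\sum_{t\in\cR}\chi(t)(p^ej_t+e'o_t)+\frac{\zeta(\fB)}{[H:E]}=0.
\end{equation}

On $\psi^{-1}$-eigenspaces, the divisor map of $H^\times\otimes\Qb$ is bijective, because $\psi$ is totally odd. So this eigenspace contains a unique $u_\chi$ whose divisor away from $\fp_1$ is $\fB$ and which has $\ord_{w_0}u_\chi=\sum\chi(t)o_t$. The id\`ele class character $\zeta$ vanishes on $u_\chi$. Each of the $[H:E]$ places above $\fp_1$ contributes $\lg\iota(u_\chi)$, so
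\[
\lg\iota(u_\chi)+\frac{\zeta(\fB)}{[H:E]}=0.
\]
Comparison with \eqref{recip} gives
\begin{equation}\label{uchi}
\log_p\iota(u_\chi)=\sum_{t\in\cR}\chi(t)j_t,\qquad\ord_p\iota(u_\chi)=\sum_{t\in\cR}\chi(t)o_t.
\end{equation}

By Brumer's theorem \cite{Bru}, the map $(\log_p,\ord_p)\circ\iota$ is injective on $H^\times\otimes\Qb$. Hence $u_\chi$ depends only on $\chi$, and not on $\tilde\chi$ or the $\mu_v$. The coefficients of \eqref{divB} are built from values of these characters and from rational numbers. So an automorphism $\sigma$ of the coefficient field sends $u_\chi$ to $u_{\sigma\chi}$. Therefore
\[
u=\frac1{|\cR|}\sum_{\chi\text{ odd}}u_\chi
\]
lies in $H^\times\otimes\Q$.

If $z/\bar z=t$, then $\rec(z)$ multiplies $u_\chi$ by $\chi(t)^{-1}$. For $t\in\cR$, Fourier inversion of \eqref{uchi} gives
\[
\log_p\iota(\rec(z)u)=j_t,\qquad\ord_p\iota(\rec(z)u)=o_t.
\]
The kernel of $(\log_p,\ord_p)$ on $\C_p^\times$ consists of the roots of unity. Taking $t=1$ proves (1), and in particular the algebraicity of $J[x]$.

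For (2), choose $\Gamma$ at the outset so small that $J_t$ is defined on $\Gamma_t$. For $t\in\cR$ the claim then follows from Proposition \ref{series}(2). Multiplying $t$ by $K_T^p$ changes nothing, and multiplying it by $\gamma\in T(\Q)$ raises both sides to the power $\sgn(\gamma)$. This covers all $t$. Statement (3) is read off from \eqref{bnu} and \eqref{divB}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gen}]
A totally even ring class character of conductor prime to $p$ is a quotient of two totally odd ones. So it suffices to find, for every odd $\chi$ trivial on $T(\Q_p)$, a $p$-adic Borcherds product with $u_\chi\neq0$. An automorphism over $E$ that fixes its value then lies in the kernel of $\psi$.

Take $L=M\cO_E[1/p]$ with $M$ sufficiently divisible, and $\beta=1+L$. Then $K_v(\alpha)\neq0$ for all $v\nmid p$. Apply Dirichlet's theorem to a ray class of $F$. For a suitable fixed $j$, we find infinitely many primes $v\notin S$ of degree one, each with a totally positive $p$-integral $\nu$ such that
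\[
(\nu/\alpha)=p^{2j}\fp_1v
\]
and $\nu$ is close to $\alpha$ at the places of $S$ prime to $p$. The product formula gives $\Diff(\nu)=\{\fp_1,v\}$, and $b_\beta(\nu)\neq0$. After multiplying $\nu$ by a unit in a fixed congruence subgroup, its trace $m$ is $O(\sqrt{\mathrm Nv})$.

Suppose that $\nu'$ also contributes to $B_v(m,\beta)$. Then $\nu-\nu'$ lies in a fixed lattice of rank one, consisting of elements of trace zero. It is divisible by $v$, so it is $\mathrm Nv$ times an element of that lattice once $\mathrm Nv$ is large. As its size is $O(\sqrt{\mathrm Nv})$, it vanishes. Hence $B_v\neq0$ for infinitely many $v$.

Each index $(m,\beta)$ occurs in only finitely many $B_v$. So the linear forms $c\mapsto\langle c,B_v\rangle$ span a space of infinite dimension. The coefficient families of $p$-adic Borcherds products have finite corank, so one of them has some $n_v\neq0$. For this family $\fB\neq0$, and therefore $u_\chi\neq0$.
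\end{proof}

\end{document}
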